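# The Donaldson–Uhlenbeck–Yau theorem on arbitrary non-compact manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every holomorphic vector bundle on every connected non-compact Hermitian manifold admits a Hermitian–Einstein metric. No stability, completeness or asymptotic hypothesis is needed. In complex dimension at least two we also prove a Runge theorem for these metrics, and we show that the space of Hermitian–Yang–Mills connections is weakly homotopy equivalent to the space of all holomorphic structures. In particular, every non-compact Calabi–Yau threefold carries instantons with holonomy $SU(r)$ for every $r\ge2$. The same argument gives the Eells–Sampson and Corlette existence theorems on every connected non-compact Riemannian manifold of dimension at least three, with no energy or reductivity assumption.

## 1. Introduction

Let $E$ be a holomorphic vector bundle on a Hermitian manifold $(X,\omega)$, and let $\lambda$ be a smooth real function, for instance a constant. The Hermitian–Einstein, or Hermitian–Yang–Mills, equation for a metric $h$ on $E$ is
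$$i\Lambda_\omega F_h=\lambda\,\mathrm{Id}_E. \tag{1}$$
If $X$ is compact Kähler and $\lambda$ is the constant dictated by the degree, then (1) is solvable exactly when $E$ is polystable [D1, UY]. See [LY] for compact Hermitian manifolds.

Our starting point is Fowdar's paper [F]. It notes that no general version of this correspondence is known on non-compact manifolds. It constructs abelian instantons on $\mathcal O_{\mathbb{CP}^2}(-3)$ by symmetry reduction, and reports that it could not find new non-abelian ones.

### Previous results

The general existence theorems on non-compact manifolds start from a reference metric $h_0$ that behaves well at infinity, and they restrict the geometry of $X$.

- Simpson [Si], Mochizuki [Mo] and Wu–Zhang [WZ1] assume a bound on $\Lambda F_{h_0}$ and analytic stability of $(E,h_0)$.
- Bando [Ba], Ni–Ren [NR] and Ni [Ni] assume decay or integrability of $\Lambda F_{h_0}$, together with hypotheses on the potential theory of $X$.
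- Sá Earp [Sa], Jacob–Walpuski [JW] and J. Zhang [ZJ] treat specific asymptotic geometries, under stability conditions on a compactification or at infinity.

These theorems give solutions controlled by $h_0$. They do not determine which bundles admit a solution at all. We settle that question.

### New results

A manifold is *open* if it is connected, non-compact and without boundary. A compact subset $K$ is *Runge* if no component of its complement is relatively compact. Spaces of sections carry the $C^\infty_{\rm loc}$ topology. For two metrics put $d(h,k)=|\log(h^{-1}k)|$.

**Theorem A.** *Let $(X,\omega)$ be an open Hermitian manifold of complex dimension $n\geq2$. Let $E$ be any holomorphic vector bundle and $\lambda$ any smooth real function.*

1. *(Existence.) Equation (1) has a smooth solution on $X$.*
2. *(Runge approximation.) A solution defined near a Runge set $K$ can be approximated in $C^k(K)$, for every $k$, by global solutions.*
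3. *(Density in measure.) For every smooth metric $h_0$ and every $\varepsilon>0$ there is a global solution $h$ with $\operatorname{vol}\{d(h,h_0)>\varepsilon\}<\varepsilon$.*
4. *(Uniqueness up to homotopy.) The space of global solutions is weakly contractible.*

For $n=1$ existence is classical, because $E$ is trivial and the Poisson equation is solvable. For line bundles, parts 1 and 2 are the linear theorems of Malgrange and Lax [Ma, La].

Theorem A upgrades to a correspondence in which no stability condition appears.

**Theorem B.** *Let $X,\omega,\lambda$ be as above and let $(E,h_0)$ be a smooth Hermitian vector bundle. Let $\mathcal A^{1,1}$ be the space of unitary connections with $F^{0,2}=0$, that is, of holomorphic structures on $E$. Let $\mathcal A^{\rm HYM}$ be the subspace where $i\Lambda F=\lambda\,\mathrm{Id}$. Then $\mathcal A^{\rm HYM}$ meets every complex gauge orbit, and the inclusion $\mathcal A^{\rm HYM}\hookrightarrow\mathcal A^{1,1}$ is a weak homotopy equivalence.*

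**Corollary C.** *If $E$ has rank $r\ge2$, the solution in Theorem A(1) can be chosen with holonomy containing $SU(r)$. If $\lambda=0$ and $\det E$ is holomorphically trivial, it can be chosen with holonomy equal to $SU(r)$. In particular, every open Calabi–Yau threefold carries instantons with holonomy $SU(r)$ for all $r\ge2$. On $\mathcal O_{\mathbb{CP}^2}(-3)$ with Calabi's metric, every smooth $SU(r)$-bundle carries one.*

The method also applies to harmonic maps. For compact domains the basic existence theorems are those of Eells–Sampson [ES] and, for reductive representations, Corlette [C1]. Known extensions to non-compact domains assume finite energy [SY, C2], control of the tension field at infinity [LT, DW], or analytic stability [WZ2].

**Theorem D.** *Let $M$ be an open Riemannian manifold of dimension at least $3$, not necessarily complete.*

1. *Let $\pi_1(M)$ act in any way by isometries on a Hadamard manifold $Z$. Then the four assertions of Theorem A hold for equivariant harmonic maps $\widetilde M\to Z$. In particular, every flat vector bundle on $M$ has a harmonic metric.*
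2. *Let $N$ be complete with non-positive sectional curvature. Then the inclusion of the space of harmonic maps into $C^\infty(M,N)$ is a weak homotopy equivalence. In particular, every map $M\to N$ is homotopic to a harmonic map.*

We claim no growth bound at infinity, and finite energy is impossible in general. For example, let $E$ be a bundle that is not polystable on a compact connected Kähler manifold $\overline X$ of dimension at least two, and let $\lambda$ be constant. Theorem A solves (1) on the complement of any one point. Every such solution has $\int|F_h|^2=\infty$, since otherwise it would extend smoothly to $\overline X$ by [BS, Theorem 2].

### The idea

Equation (1) is linear on metrics of the form $e^{uA}$ in a holomorphic frame, where $u$ is a function and $A$ is a constant Hermitian matrix. Starting from an arbitrary metric, we concentrate the error in many tiny cores on which the metric has this form. We extend this form along thin tubes, at negligible cost in $L^1$. The linear Lax–Malgrange argument then carries the error away through the tubes. The metric may become enormous there, but this creates no nonlinear error. Finally we correct the approximate solution by a Dirichlet problem, with an estimate that depends only on the $L^1$ norm of the error.

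The cells used to concentrate the error rest on Newton's theorem that a uniform ball and a point mass have the same exterior potential. We pack them as in Hashin's coated-sphere assemblages. An earlier nonlinear Runge theorem is Donaldson's for four-dimensional instantons [D3]. It works by gluing in instantons, which changes the bundle.

## 2. A general theorem

Let $M$ be an open Riemannian manifold of real dimension $m\ge3$. Let
$$L=a^{ij}\partial_i\partial_j+b^i\partial_i$$
be an operator on $M$ with smooth real coefficients and $(a^{ij})>0$. Let $Z$ be a Hadamard manifold, that is, complete, simply connected and of non-positive curvature. Let $Y\to M$ be a smooth bundle with fibre $Z$ and structure group $\operatorname{Isom}(Z)$, and let $d$ be the distance in the fibres.

For sections $f,g$ and a function $\theta$ with values in $[0,1]$, put
$$[f,g]_\theta=\exp_f(\theta\exp_f^{-1}g).$$
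This depends smoothly on $f,g,\theta$. The bundle $Y$ has smooth sections because $Z$ is contractible. The exponential map along one of them identifies $Y$ with a vector bundle, and we use this to define $C^k$ distances. We write $f\approx_\varepsilon g$ if $\operatorname{vol}\{d(f,g)>\varepsilon\}<\varepsilon$.

Fix a compact metric space $P$. A *family* is a collection of smooth objects depending continuously on $p\in P$ in $C^\infty_{\rm loc}$. For existence and approximation the reader may take $P$ to be a point.

For each $p$, let $\tau_p$ be a differential operator taking a section $f$ to a vertical vector field along $f$. We make three assumptions.

**(A1) Local form.** Each point has a coordinate neighbourhood $U$ and a family of fibrewise isometric trivialisations $Y|_U\cong U\times Z$ in which $\tau_p$ becomes an operator $\tau$ independent of $p$. In coordinates on $Z$,
$$\tau(f)=Lf+\Gamma(x,f)(df,df), \tag{2}$$
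where $\Gamma$ is a smoothly varying vector-valued quadratic form. For every geodesic $\gamma:\mathbb R\to Z$ and every smooth real function $u$,
$$\tau(\gamma\circ u)=(Lu)\,\gamma'(u). \tag{3}$$

**(A2) Dirichlet problem.** Let $\Omega\Subset M$ be a smooth domain, $f$ a smooth section and $p\in P$. There is a section $g$, smooth on $\overline\Omega$, with $\tau_pg=0$ and $g=f$ on $\partial\Omega$.

**(A3) Comparison.** There is a smooth function $\delta$ on $Y\times_MY$, vanishing on the diagonal, with $\delta\ge\psi(d)$ for some continuous strictly increasing $\psi$ with $\psi(0)=0$. For all $p$ and all local sections $f,g$,
$$L\,\delta(f,g)\ge-|\tau_pf|-|\tau_pg|.$$

**Theorem 2.1.** *Assume (A1)–(A3). Let $K$ be a Runge set, possibly empty. Let $f_p$ be a family of sections of $Y$ with $\tau_pf_p=0$ on a fixed neighbourhood of $K$. For every $k$ and every $\varepsilon>0$ there is a family $g_p$ with $\tau_pg_p=0$ on $M$ such that, for all $p$:*

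- *(i) $\|g_p-f_p\|_{C^k(K)}<\varepsilon$;*
- *(ii) $g_p\approx_\varepsilon f_p$;*
- *(iii) $g_p=f_p$ if $\tau_pf_p=0$ on all of $M$.*

**Corollary 2.2.** *For a single operator $\tau$ satisfying (A1)–(A3), the four assertions of Theorem A hold for the equation $\tau f=0$.*

*Proof.* For assertions 1 and 3, take $P$ a point and $K=\emptyset$. For assertion 2, first extend the local solution to a smooth global section by geodesic interpolation with a cut-off function. For assertion 4, take a continuous map from a sphere to the space of solutions. By geodesic contraction it extends to a family of sections parametrised by the closed ball $P$. Theorem 2.1 replaces this by a family of solutions, and by (iii) nothing changes on the sphere. ∎

## 3. Moving the error inside a ball

In this section we work in a chart $U$ as in (A1).

**Lemma 3.1.** *Let $T\subset U$ be open and connected, and let $V$ be an open set meeting $T$. For $\varphi\in L^1(T)$ and $\eta>0$ there is $w\in C_c^\infty(T)$ with $\int_{T\setminus V}|\varphi+Lw|<\eta$.*

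*Proof.* This is the duality argument of [La, Ma]. Suppose $y\in L^\infty(T\setminus V)$ annihilates $Lw$ for all $w\in C_c^\infty(T)$. Extend $y$ by zero to $T$. Then $L^*y=0$ in $T$, so $y$ is smooth. It vanishes on $T\cap V$, hence on $T$ by unique continuation [Ar]. The Hahn–Banach theorem now shows that the functions $Lw$ are dense in $L^1(T\setminus V)$. ∎

**Lemma 3.2.** *Let $\ell\subset U$ be a smooth embedded closed curve and let $\eta>0$. There is a smooth $\kappa:U\to[0,1]$, equal to $1$ near $\ell$ and compactly supported in any prescribed neighbourhood of $\ell$, with*
$$\int_{\operatorname{supp}\kappa}\bigl(1+|d\kappa|^2+|L\kappa|\bigr)<\eta .$$

*Proof.* Let $t$ be the distance to $\ell$ in the metric inverse to $(a^{ij})$. Near $\ell$ we have $Lt=(m-2)/t+O(1)$, so $L\log t=(m-3)t^{-2}+O(t^{-1})$. Fix a smooth $\Theta:\mathbb R\to[0,1]$ equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$. For large $R$ put $\kappa=\Theta(-R^{-1}\log t)$. Its derivatives are supported in $\{e^{-2R}\le t\le e^{-R}\}$, where
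$$|d\kappa|^2+|L\kappa|\le C\bigl(R^{-2}t^{-2}+(m-3)t^{-2}+t^{-1}\bigr).$$
Since $m\ge3$, integrating against $t^{m-2}dt$ gives $O(1/R)$. The volume of the support also tends to zero. ∎

The next proposition is the main step.

**Proposition 3.3.** *Let $B\Subset U$ be a coordinate ball and $V\subset B$ a non-empty open set. Let $f_p:U\to Z$ be a family and let $\varepsilon>0$. There is a family $f'_p$, equal to $f_p$ outside a fixed compact subset of $B$, such that*
$$\int_{B\setminus V}|\tau(f'_p)|<\varepsilon,\qquad f'_p\approx_\varepsilon f_p,$$
*and such that $f_p'=f_p$ whenever $\tau(f_p)=0$ on $B$.*

*Proof.* **Step 1: one cell.** Fix $x_0\in B$ and put $L_0=a^{ij}(x_0)\partial_i\partial_j$. Let $r$ be the distance from $x_0$ in the flat metric whose Laplacian is $L_0$. For small $\rho>0$ define $\sigma$ by $\sigma^{m-3/2}=\rho^m$. Then $\sigma/\rho\to0$ as $\rho\to0$, and
$$\rho^m\sigma^{2-m}=\sigma^{1/2},\qquad \sigma^{m-1}=\sigma^{1/2}\rho^m. \tag{4}$$
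Call $D=\{r<\rho\}$ a *cell* and $Q=\{r<\sigma\}$ its *core*. Assume $\overline D\subset B$ and $2\sigma<\rho$. Constants in this step are independent of $x_0$, $\rho$ and $p$.

Choose a smooth function $\beta(r)$ with values in $[0,1]$, equal to $1$ for $r\le\rho-\rho^2$ and compactly supported in $D$. For $r>0$ put
$$u(r)=-\int_r^\rho t^{1-m}\int_t^\rho s^{m-1}\beta(s)\,ds\,dt .$$
Then
$$L_0u=-\beta,\qquad |\nabla^ju|\le C\rho^mr^{2-m-j}\quad(j=0,1,2). \tag{5}$$
Modify $u$ in $\{r<\sigma/2\}$ so that $u\in C_c^\infty(D)$. We use (5) only outside $Q$. Also choose a cut-off function $\chi$, equal to $1$ on $Q$ and supported in $\{r\le2\sigma\}$, with $|\nabla^j\chi|\le C\sigma^{-j}$ for $j\le2$.

Put $z_p=f_p(x_0)$ and $\xi_p=\tau(f_p)(x_0)\in T_{z_p}Z$. Define
$$s_p=\min(1,|\xi_p|/\rho),\qquad \zeta_p=\max(0,1-\rho/|\xi_p|)\,\xi_p,$$
with $\zeta_p=0$ if $\xi_p=0$. These are continuous in $p$, and $|\zeta_p-\xi_p|\le\rho$. For each $p$ we have $s_p=1$ or $\zeta_p=0$. Set
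$$\gamma_p(t)=\exp_{z_p}(t\zeta_p),\qquad v_p=\exp_{z_p}^{-1}\circ f_p,\qquad f^1_p=\exp_{z_p}\bigl((1-s_p\chi)v_p+u\zeta_p\bigr).$$
Then $f_p^1=f_p$ outside a compact subset of $D$. We claim that for small $\rho$:

- (a) $d(f_p^1,f_p)\le C\rho^{1/2}$ on $D\setminus Q$, and $\int_{D\setminus Q}|\tau(f^1_p)|\le C\rho^{1/2}\operatorname{vol}D$;
- (b) if $s_p=1$, then $f^1_p=\gamma_p\circ u$ on $Q$;
- (c) if $\zeta_p=0$, then $\int_Q|\tau(f_p^1)|\le C\rho^{1/2}\operatorname{vol}D$.

Claim (b) is immediate. For the others, drop the index $p$ and use normal coordinates at $z$. These points range over a compact subset of $Z$, so $\Gamma$ is uniformly bounded in $C^1$ on the product of $\overline B$ with the unit ball. In case (c), $f^1$ is represented on $Q$ by $(1-s)v$. So $|\tau(f^1)|\le C$ on $Q$, and (c) follows from $\sigma^m=\sigma^{3/2}\rho^m$.

For (a), put $e=-s\chi v+u\zeta$. Since $|v|\le Cr$, (4) and (5) give $|e|\le C\sigma^{1/2}$ on $D\setminus Q$. This proves the distance bound. By (2), on $D\setminus Q$ we have
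$$\tau(v+e)=\tau(v)+Le+O(|e|+|de|+|de|^2).$$
Here $\tau(v)=\xi+O(\rho)=\zeta+O(\rho)$, and
$$Le=-\beta\zeta+\bigl((L-L_0)u\bigr)\zeta-sL(\chi v).$$
We have $|(L-L_0)u|+|du|\le C\rho^mr^{1-m}$. The function $\chi v$ is supported in $\{r\le2\sigma\}$, with $|d(\chi v)|\le C$ and $|L(\chi v)|\le C/\sigma$. Therefore, on $D\setminus Q$,
$$|\tau(f^1)|\le C\Bigl(\rho+\sigma^{1/2}+(1-\beta)+\rho^mr^{1-m}+\rho^{2m}r^{2-2m}+\sigma^{-1}\mathbf 1_{\{r\le2\sigma\}}\Bigr).$$
The integral of the right side over $D\setminus Q$ is at most
$$C\bigl(\rho^{m+1}+\sigma^{1/2}\rho^m+\rho^{2m}\sigma^{2-m}+\sigma^{m-1}\bigr).$$
By (4) this is at most $C\rho^{m+1/2}$, which proves (a).

**Step 2: packing.** The cells are ellipsoids of uniformly bounded eccentricity. By Vitali's covering theorem, finitely many cells $D_i$ with disjoint closures and arbitrarily small radii cover $B$ up to a set of arbitrarily small volume. On the uncovered set $|\tau(f_p)|$ is uniformly bounded.

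Perform Step 1 in each cell, with data $Q_i,u_i,s_{p,i},\zeta_{p,i},\gamma_{p,i}$, and again call the result $f^1_p$. By (a) and (c) we can arrange that, for all $p$,
$$\int_{B\setminus\bigcup Q_i}|\tau(f_p^1)|+\sum_{i:\ \zeta_{p,i}=0}\int_{Q_i}|\tau(f^1_p)|<\frac\varepsilon3. \tag{6}$$
We can also arrange that $d(f_p^1,f_p)\le\varepsilon$ outside the cores, and that $\sum\operatorname{vol}Q_i<\min(\varepsilon/2,\operatorname{vol}V)$. From now on the cells are fixed.

**Step 3: tubes.** The open set $B\setminus\bigcup_{j\ne i}\overline Q_j$ is connected, contains $Q_i$, and meets $V$. Choose in it a smooth embedded closed curve $\ell_i$ meeting both $Q_i$ and $V$. Since $m\ge3$, we may take these curves pairwise disjoint.

Take $\kappa_i$ from Lemma 3.2, with pairwise disjoint supports $S_i\subset B\setminus\bigcup_{j\neq i}\overline Q_j$. Define
$$f_p^2=[\,f_p^1,\ \gamma_{p,i}\circ u_i\,]_{s_{p,i}\kappa_i}\quad\text{on }S_i,$$
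and $f^2_p=f^1_p$ elsewhere. The maps $(x,\theta)\mapsto[f_p^1(x),\gamma_{p,i}(u_i(x))]_\theta$ form a family of smooth maps on $\overline B\times[0,1]$, fixed before $\kappa_i$ is chosen. So (2) and the chain rule give
$$|\tau(f_p^2)|\le C'\bigl(1+|d\kappa_i|^2+|L\kappa_i|\bigr)\quad\text{on }S_i,$$
where $C'$ depends on the cells but not on $\kappa_i$ or $p$. By Lemma 3.2 we can arrange that
$$\sum_i\int_{S_i}|\tau(f_p^2)|<\frac\varepsilon3,\qquad \sum_i\operatorname{vol}S_i<\frac\varepsilon2. \tag{7}$$

Let $T_i$ be the union of $Q_i$ with an open tubular neighbourhood of $\ell_i$ on which $\kappa_i=1$. The sets $T_i$ are open, connected and pairwise disjoint, and each meets $V$. If $s_{p,i}=1$, then $f_p^2=\gamma_{p,i}\circ u_i$ on all of $T_i$. On the tube this holds by definition, and on the core it follows from (b).

**Step 4: linear correction.** By Lemma 3.1, choose $w_i\in C_c^\infty(T_i)$ with
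$$\sum_i\ \max_p|\zeta_{p,i}|\int_{T_i\setminus V}|L(u_i+w_i)|<\frac\varepsilon3. \tag{8}$$
Put $f'_p=f^2_p$ outside $\bigcup T_i$. On $T_i$ put
$$f'_p=\begin{cases}\gamma_{p,i}\circ(u_i+w_i)&\text{if }s_{p,i}=1,\\ f_p^2&\text{if }\zeta_{p,i}=0.\end{cases}$$
The two conditions define closed sets covering $P$. Where both hold, $\gamma_{p,i}$ is constant and the two definitions agree. Thus $f'_p$ is a family of smooth maps.

If $s_{p,i}=1$, then (3) gives the exact identity $|\tau(f'_p)|=|\zeta_{p,i}|\,|L(u_i+w_i)|$ on $T_i$, however large $w_i$ is. So these sets $T_i\setminus V$ are controlled by (8). On the rest of $B\setminus V$ we have $\tau(f'_p)=\tau(f_p^2)$, which is controlled by (7) on $\bigcup S_i$ and by (6) elsewhere. Hence $\int_{B\setminus V}|\tau(f_p')|<\varepsilon$.

Outside $\bigcup(Q_i\cup S_i)$ we have $f'_p=f^1_p$, so $f_p'\approx_\varepsilon f_p$. Finally, if $\tau(f_p)=0$ on $B$, then all $s_{p,i}$ and $\zeta_{p,i}$ vanish, and no step changes $f_p$. ∎

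## 4. Proof of Theorem 2.1

**Lemma 4.1.** *Suppose that $p_\nu\to p$, that $\tau_{p_\nu}g_\nu=0$ on an open set, and that $g_\nu$ converges locally uniformly there. Then $g_\nu$ converges in $C^\infty_{\rm loc}$.*

*Proof.* Work on a small closed ball $\overline B$ in the trivialisations of (A1). The $g_\nu$ are bounded and equicontinuous, and $|Lg_\nu|\le C|dg_\nu|^2$. Let $x_\nu$ maximise $\operatorname{dist}(x,\partial B)\,|dg_\nu(x)|$.

Suppose that the maxima tend to infinity along a subsequence. Then $c_\nu=|dg_\nu(x_\nu)|\to\infty$. For large $\nu$ the maps $G_\nu(y)=g_\nu(x_\nu+y/c_\nu)$ satisfy $|dG_\nu(0)|=1$, and $|dG_\nu|\le2$ for $|y|\le1$. Interior $W^{2,q}$ estimates bound them in $C^{1,\alpha}$ on $\{|y|\le1/2\}$. Their oscillation tends to zero by equicontinuity. This contradicts $|dG_\nu(0)|=1$.

So the gradients are locally bounded. Elliptic bootstrapping in (2) then bounds all derivatives. ∎

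**Proposition 4.2.** *Under the hypotheses of Theorem 2.1, let $K'$ be any compact set. There is a family of smooth sections on $M$ that satisfies (i)–(iii) and solves the equation on a fixed neighbourhood of $K'$.*

*Proof.* Let $O\supset K$ be an open set on which $\tau_pf_p=0$ for all $p$. Choose a smooth domain $\Omega\Subset M$ containing $K\cup K'$.

*Moving the error out of $\Omega$.* Call a ball *admissible* if it is a coordinate ball, relatively compact in a chart from (A1), whose closure misses $K$. Cover $\overline\Omega\setminus O$ by finitely many admissible balls. Since $K$ is Runge, no component of $M\setminus K$ lies in $\overline\Omega$. So each of these balls is joined, by a finite chain of overlapping admissible balls, to one that meets $M\setminus\overline\Omega$.

List all the balls as $B_1,\dots,B_J$, in decreasing order of the length of the shortest such chain within the collection. Then each $B_i$ contains a non-empty open set $V_i$ lying either in $M\setminus\overline\Omega$ or in some $B_j$ with $j>i$. The set
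$$O'=(O\cap\Omega)\setminus\textstyle\bigcup_i\overline B_i$$
is an open neighbourhood of $K$.

Now let $\eta>0$. Apply Proposition 3.3 successively to $(B_1,V_1),\dots,(B_J,V_J)$, each time with tolerance $\eta/J$. After step $i$, the integral of the error over
$$\Omega_i=\Omega\setminus\textstyle\bigcup_{j>i}B_j$$
is at most $i\eta/J$. Indeed $\Omega_0\subset O$, we have $\Omega_i\subset\Omega_{i-1}\cup(B_i\setminus V_i)$, and step $i$ changes nothing near $\Omega_{i-1}$. We obtain a family $\hat f_p$ with
$$\int_\Omega|\tau_p\hat f_p|\le\eta,\qquad \hat f_p\approx_\eta f_p,\qquad \hat f_p=f_p\ \text{ on }O'. \tag{9}$$
If $f_p$ is a global solution, then $\hat f_p=f_p$. The sets $\Omega$ and $O'$ do not depend on $\eta$.

*Solving on $\Omega$.* By (A2), let $\hat g_p$ solve $\tau_p\hat g_p=0$ in $\Omega$ with the boundary values of $\hat f_p$. It is unique by (A3) and the maximum principle. The same two facts give
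$$\sup_\Omega\delta(\hat g_p,\hat g_q)\le\sup_{\partial\Omega}\delta(\hat f_p,\hat f_q)+C\sup_\Omega|\tau_p\hat g_q| .$$
For fixed $q$, the right side tends to zero as $p\to q$, by (A1). By Lemma 4.1, $\hat g_p$ is therefore a family on $\Omega$.

*Estimating the correction.* Let $y_p$ solve
$$Ly_p=-|\tau_p\hat f_p|\ \text{ in }\Omega,\qquad y_p=0\ \text{ on }\partial\Omega .$$
By (A3) and the maximum principle, $0\le\delta(\hat g_p,\hat f_p)\le y_p$. By the Fredholm alternative there is a smooth $\varphi$ on $\overline\Omega$ with $L^*\varphi=-1$ and zero boundary values. Then
$$\int_\Omega y_p=\int_\Omega\varphi\,|\tau_p\hat f_p|\le C\eta , \tag{10}$$
where $C$ depends only on $L$ and $\Omega$. In particular it does not depend on $\hat f_p$.

On $O'$ we have $Ly_p=0$. So (10) and interior estimates give $y_p=O(\eta)$ on each compact subset of $O'$. As $\eta\to0$, it follows that $\hat g_p\to f_p$ locally uniformly on $O'$, uniformly in $p$. By Lemma 4.1 and compactness of $P$, the convergence holds in $C^k(K)$, uniformly in $p$. Moreover, (10) gives
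$$\operatorname{vol}\{x\in\Omega:\ d(\hat g_p,\hat f_p)>\varepsilon/2\}\le C\eta/\psi(\varepsilon/2).$$

Choose $\theta\in C_c^\infty(\Omega)$ with values in $[0,1]$ and equal to $1$ near $K\cup K'$. Take the family $[\hat f_p,\hat g_p]_\theta$, extended by $\hat f_p$ outside $\Omega$. It solves the equation near $K'$. For small $\eta$ it satisfies (i) and (ii), by (9) and the estimates above. It satisfies (iii) by uniqueness for the Dirichlet problem. ∎

*Proof of Theorem 2.1.* The union of a compact set with the relatively compact components of its complement is a Runge set. So there is an exhaustion of $M$ by Runge sets $K_j$ with $K_0=K$ and $K_j\subset\operatorname{int}K_{j+1}$.

Put $f_p^{(0)}=f_p$. Given a family $f_p^{(j)}$ solving the equation near $K_j$, apply Proposition 4.2 with $(K_j,K_{j+1},k+j,2^{-j-2}\varepsilon)$ in place of $(K,K',k,\varepsilon)$. This gives $f_p^{(j+1)}$.

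The sequence is Cauchy in $C^\infty_{\rm loc}$, uniformly in $p$. Its limit $g_p$ is therefore a family of global solutions. Summing the errors gives (i) and (ii). If $f_p$ is a global solution, the sequence is constant, which gives (iii). ∎

## 5. Hermitian–Yang–Mills connections

Let $E\to X$ be a smooth complex vector bundle of rank $r$ with a family of holomorphic structures $\bar\partial_p$. Take $M=X$, so that $m=2n\ge4$, and
$$L=i\Lambda\partial\bar\partial=g^{j\bar k}\partial_j\partial_{\bar k}.$$

Let $Y$ be the bundle of Hermitian inner products on $E$. A vertical tangent vector at $h$ has the form $h(S\cdot,\cdot)$ with $S$ self-adjoint for $h$, and we give it the squared norm $\operatorname{tr}S^2$. The fibre $Z=GL(r,\mathbb C)/U(r)$ is then a Hadamard manifold, with the distance $d$ of the introduction. Put
$$\tau_p(h)=h\bigl((\lambda-i\Lambda F_{p,h})\,\cdot\,,\cdot\bigr),$$
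where $F_{p,h}$ is the Chern curvature of $(\bar\partial_p,h)$.

The next lemma is needed only for Theorem B. It is the usual proof of the integrability theorem, as in [DK, §2.2], with a parameter.

**Lemma 5.1.** *Each point has a neighbourhood carrying a family of $\bar\partial_p$-holomorphic frames.*

*Proof.* In a family of smooth frames on a polydisc about $0$, write $\bar\partial_p=\bar\partial+\sum\alpha_j\,d\bar z_j$. Suppose inductively that $\alpha_1=\dots=\alpha_{j-1}=0$. Integrability implies that $\alpha_j$ is holomorphic in $z_1,\dots,z_{j-1}$.

Let $\mathcal C$ be the Cauchy transform in $z_j$, and let $\chi(z_j)$ be a cut-off function equal to $1$ near $0$. Shrink the polydisc and the support of $\chi$. Then $G\mapsto\mathcal C(\chi\alpha_jG)$ has norm at most $1/3$ on bounded continuous matrix functions of $z_j$, uniformly in $p$ and the other variables.

A Neumann series now solves $G+\mathcal C(\chi\alpha_jG)=I$ with $|G-I|\le1/2$. The solution is smooth in the other variables and holomorphic in $z_1,\dots,z_{j-1}$, and it is continuous in $p$ together with all these derivatives. It satisfies $\partial_{\bar j}G+\chi\alpha_jG=0$, so elliptic regularity in $z_j$ shows that $G$ is a family of smooth functions. After changing frame by $G$ we have $\alpha_1=\dots=\alpha_j=0$ near $0$. ∎

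**Verification of (A1).** On a small ball take these frames and solve $L\varphi=\lambda$. Represent $h$ by the matrix $H$ of $e^\varphi h$. This is a family of fibrewise isometric trivialisations. Since $F_{e^\varphi h}=\bar\partial(H^{-1}\partial H)$, the operator becomes
$$\tau(H)=H\,g^{j\bar k}\partial_{\bar k}(H^{-1}\partial_jH)=LH-g^{j\bar k}\,\partial_{\bar k}H\,H^{-1}\partial_jH. \tag{11}$$
This has the form (2). The geodesics of $Z$ are $\gamma(t)=G^*e^{tA}G$, with $G$ invertible and $A$ Hermitian. For $H=\gamma\circ u$ we have $H^{-1}\partial_jH=(\partial_ju)\,G^{-1}AG$, and (3) follows.

**Verification of (A2).** We use the following theorem. On a compact connected Hermitian manifold with non-empty smooth boundary, every holomorphic vector bundle has a smooth metric with $\Lambda F=0$ and prescribed smooth boundary values. This is due to Donaldson [D2] in the Kähler case and to X. Zhang [ZX] in general; see also [WZ1, §3]. Multiplying this metric by $e^{-\varphi}$, where $L\varphi=\lambda$ and $\varphi|_{\partial\Omega}=0$, gives (A2).

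**Verification of (A3).** We use the standard logarithmic form of Donaldson's distance,
$$\delta(h,k)=\log\frac{\operatorname{tr}(h^{-1}k)+\operatorname{tr}(k^{-1}h)}{2r}.$$
If $h^{-1}k$ has eigenvalues $e^{\mu_j}$, then
$$\delta=\log\Bigl(\frac1r\sum_j\cosh\mu_j\Bigr)\ge\log\Bigl(1+\frac{d^2}{2r}\Bigr).$$
The pair $s=(\mathrm{Id},\mathrm{Id})$ is a nowhere vanishing holomorphic section of
$$\operatorname{Hom}((E,h),(E,k))\oplus\operatorname{Hom}((E,k),(E,h)),$$
and $\delta=\log(|s|^2/2r)$. Let $R$ be the curvature of this bundle. The Bochner formula and the Cauchy–Schwarz inequality give
$$L\log|s|^2\ge-\langle i\Lambda R\,s,s\rangle/|s|^2 .$$
The scalar $\lambda$ cancels in each Hom bundle, so the operator norm of $i\Lambda R$ is at most $|\tau_ph|+|\tau_pk|$. This proves (A3).

**Proof of Theorem A.** Apply Corollary 2.2. ∎

**Proof of Theorem B.** Let $P$ be a closed ball of any dimension $\ge0$. Let $A_p\in\mathcal A^{1,1}$ be a family with $A_p\in\mathcal A^{\rm HYM}$ for $p\in\partial P$, and let $\bar\partial_p$ be the corresponding holomorphic structures.

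Apply Theorem 2.1 with $K=\emptyset$ and $f_p=h_0$. We obtain a family of metrics $h_p=h_0(b_p\cdot,\cdot)$ solving (1) for $\bar\partial_p$, with $b_p=\mathrm{Id}$ for $p\in\partial P$. For $t\in[0,1]$ let $A_{p,t}$ be the Chern connection of $h_0$ and
$$b_p^{t/2}\circ\bar\partial_p\circ b_p^{-t/2}.$$
The map $b_p^{1/2}:(E,h_p)\to(E,h_0)$ is an isometry, so $A_{p,1}\in\mathcal A^{\rm HYM}$.

Thus every map $(P,\partial P)\to(\mathcal A^{1,1},\mathcal A^{\rm HYM})$ is homotopic, relative to $\partial P$, to a map into $\mathcal A^{\rm HYM}$. Hence the inclusion is a weak homotopy equivalence. The homotopy stays inside complex gauge orbits, so taking $P$ to be a point shows that every orbit meets $\mathcal A^{\rm HYM}$. ∎

**Proof of Corollary C.** Choose coordinates at a point $x$ with $g^{j\bar k}(0)=\delta^{jk}$. Choose Hermitian matrices $A_1,A_2$ such that $iA_1,iA_2$ generate the Lie algebra $\mathfrak{su}(r)$. Put
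$$S_0=(|z_1|^2-|z_2|^2)A_1+(z_1\bar z_2+z_2\bar z_1)A_2 .$$
For $H(z)=I+t^2S(z/t)$, the equation $\tau(H)=0$ on $\{|z|<t\}$ becomes, by (11),
$$g^{j\bar k}(ty)\Bigl(\partial_j\partial_{\bar k}S-t^2\,\partial_{\bar k}S\,(I+t^2S)^{-1}\partial_jS\Bigr)=0,\qquad |y|<1 .$$
At $t=0$ this is Laplace's equation, and $S_0$ solves it. The implicit function theorem gives solutions $S_t$ with the boundary values of $S_0$, and $S_t\to S_0$ in $C^{2,\alpha}$. They are smooth in the interior.

The curvatures at $x$ of the corresponding metrics $H$ tend to $-\partial\bar\partial S_0$. So for small $t$ we obtain a local solution of (1) for which the trace-free parts of the curvature values at $x$ generate $\mathfrak{su}(r)$. This is an open condition on the 2-jet of the metric. Theorem A(2), with $K=\{x\}$, gives a global solution $h$ satisfying it. By the Ambrose–Singer theorem, the holonomy algebra $\mathfrak h\subset\mathfrak u(r)$ projects onto $\mathfrak{su}(r)$. Hence $\mathfrak h\supset[\mathfrak h,\mathfrak h]=\mathfrak{su}(r)$.

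Suppose now that $\lambda=0$ and that $e$ is a nowhere vanishing holomorphic section of $\det E$. Then $L\log|e|_h^2=0$. The metric $|e|_h^{-2/r}h$ still solves (1), has the same trace-free curvature, and makes $e$ parallel. Its holonomy is therefore $SU(r)$. On a Calabi–Yau threefold, the equations $F^{0,2}=0$ and $\Lambda F=0$ are the instanton equations, and we may take $E$ trivial.

Finally, $\mathcal O_{\mathbb{CP}^2}(-3)$ deformation retracts onto $\mathbb{CP}^2$, so its $SU(r)$-bundles are classified by $c_2\in\mathbb Z$. By Schwarzenberger [Sc], every integer is $c_2$ of a holomorphic rank two bundle on $\mathbb{CP}^2$ with $c_1=0$. Pull this bundle back, add a trivial summand, and apply the preceding paragraph. ∎

## 6. Harmonic maps

Take $Y=\widetilde M\times_{\pi_1(M)}Z$ and $L=\Delta$, and let $\tau$ be the tension field. Sections of $Y$ are equivariant maps. Condition (A1) holds in flat trivialisations.

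For (A3), take $\delta=\sqrt{1+d^2}-1$. This function is smooth and convex on $Z\times Z$, and its gradient in each variable has norm at most $1$. The composition formula for the Laplacian gives
$$\Delta\,\delta(f,g)\ge d\delta(\tau f,\tau g)\ge-|\tau f|-|\tau g|. \tag{12}$$

Condition (A2) is the twisted form of Hamilton's theorem [H]; compare [C2]. We recall a proof that covers arbitrary $Z$. Put $f_1=\exp_f(-\tau f)$ and consider
$$\tau(g)+s\exp_g^{-1}f_1=0\ \text{ in }\Omega,\qquad g=f\ \text{ on }\partial\Omega,\qquad 0\le s\le1 .$$
For $s=1$, the section $f$ is a solution. By non-positive curvature, the linearisation at any solution is $-\nabla^*\nabla-A$ with $A\ge0$ of order zero. It is therefore invertible with Dirichlet conditions, and solutions continue along a differentiable path $g_s$.

Suppose the path is defined on $(s_0,1]$ with $s_0\ge0$. The vector $\tau(g_s)$ points away from $f_1$, so the first inequality of (12) gives $\Delta\delta(g_s,f_1)\ge-|\tau f_1|$. Hence the $g_s$ are uniformly bounded. The field $\xi=\partial_sg_s$ vanishes on $\partial\Omega$ and satisfies $\Delta|\xi|^2\ge-C|\xi|$, so it is uniformly bounded too. Thus $g_s$ converges uniformly as $s\to s_0$.

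Now apply the rescaling argument of Lemma 4.1 at a maximum point of $|dg_s|$ on $\overline\Omega$, using $W^{2,q}$ estimates up to the boundary. It bounds $|dg_s|$, and bootstrapping gives smooth convergence on $\overline\Omega$. So the path extends to $s_0$, and therefore to $s=0$. This proves (A2).

**Proof of Theorem D.** Part 1 is Corollary 2.2. Harmonic metrics on flat bundles are the case $Z=GL(r,\mathbb C)/U(r)$, or its real analogue.

For part 2, let $f_p:M\to N$ be a family over a closed ball $P$, harmonic for $p\in\partial P$. Since $P$ is simply connected, the family lifts to maps $\widetilde M\to\widetilde N$ that are equivariant for a single action of $\pi_1(M)$. Theorem 2.1 gives a family of equivariant harmonic maps $g_p$ that agrees with the lifts on $\partial P$. The homotopy $[f_p,g_p]_t$ descends to maps $M\to N$ and is constant on $\partial P$. Hence the inclusion is a weak homotopy equivalence. ∎

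Our proof does not cover harmonic maps from surfaces, because Lemma 3.2 fails in real dimension two.
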